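# Two obstructions to classifying unstable theories

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a theory without the 4-strong order property in which Conant-independence and 1-ð-independence are neither symmetric nor transitive. So the symmetry theorems which characterize simplicity and NSOP₃ do not extend to NSOP₄ in either proposed form. This answers questions of Mutchnik. We also prove that the existence of a countable universal graph omitting finitely many given connected subgraphs is a complete $\Pi^1_1$ property. Hence no dividing line of the usual syntactic kind captures it.

## §0 Introduction

A property of first order theories is a dividing line when something can be proved on both sides of it. In [Sh500] Shelah introduced the properties SOP$_n$ and proved non-structure theorems for them. SOP₃ gives maximality in Keisler's order, and under SOP₄ the theorems on non-existence of universal linear orders carry over. A theory for the other side was missing.

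For the lower classes, such a theory starts from symmetry. Simplicity is equivalent to symmetry of forking (Kim [Ki]), and NSOP₁ to symmetry of Kim-independence (Kaplan and Ramsey [KR]). By Mutchnik [Mu1] and Chernikov [Che], SOP₁, SOP₂ and SOP₃ coincide. So NSOP₄ is now the first level without a structure theory.

Two independence relations have been proposed there. *Conant-independence* [Mu2], which grew out of [Co] and [KRS], asks that a formula divide along every invariant Morley sequence. *1-ð-independence* [Mu3] asks that it divide along every nonforking Morley sequence. Mutchnik proved that symmetry of the first implies NSOP₄, and that symmetry or transitivity of the second implies NSOP₅. He verified symmetry in the standard examples and left the converses open.

The other theme of [Sh500] is to find a natural property of a theory which governs its universal models. It is noted there (2.8A) that some theories of graphs with forbidden cycles have no universal model below the continuum. Cherlin, Shelah and Shi [CSS] asked for an effective description of the finite sets $\mathcal C$ of finite connected graphs admitting a countable universal $\mathcal C$-free graph; see also [CS], [Ch]. They proved that local finiteness of algebraic closure suffices. Cherlin and Shi [CShi] reduced the problem for relational structures to graphs with two vertex colours, and asked whether the colours can be removed. For forbidden *induced* subgraphs the problem is undecidable (see [CS]).

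$$*\qquad *\qquad *$$

In §1 we refute these converses with a single NSOP₄ theory. The idea is that the relation needed to close up a 4-cycle can always be added, and yet it forks. Forking comes from orientations of a forest with bounded out-degree. This device is not new: see Evans, Hubička and Nešetřil [EHN] and Mutchnik's counterexample to the existence axiom [Mu4].

In §2, which is independent of §1, we show that countable universality is $\Pi^1_1$-complete. This says much more than that there is no algorithm. Simplicity, SOP$_n$ and local finiteness of algebraic closure in the model companion are all arithmetical properties of $\mathcal C$, and no arithmetical property can be the answer. On the way we reduce weak universality for relational structures to uncoloured graphs. Counter machines are used in a related way by Salo and Törmä [ST].

Both results are negative. We do not give a structure theory for NSOP₄, nor do we exclude one based on some other relation.

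## §1 NSOP₄ theories need not have symmetric independence

**1.1 Definition.** Let $T$ be complete, with monster model $\mathfrak C$, and let $M\prec\mathfrak C$ be small.

1) $T$ is NSOP₄ if, whenever $\varphi(a_i,a_j)$ holds for all $i<j<\omega$, there are tuples $c_i$ $(i\in\mathbb Z/4)$ with $\varphi(c_i,c_{i+1})$ for all $i$.

2) A *Morley sequence* over $M$ is an $M$-indiscernible sequence $\langle c_i:i<\omega\rangle$ such that no $\mathrm{tp}(c_i/Mc_{<i})$ forks over $M$. It is an *invariant* sequence if it is generated by a global $M$-invariant type. It is a *coheir* sequence if it is generated by a global type finitely satisfiable in $M$.

3) Let $\mathcal S$ assign to each $M$ a class of Morley sequences over $M$ containing all coheir sequences. A formula $\psi(z,c)$ *$\mathcal S$-divides* over $M$ if $\{\psi(z,c_i):i<\omega\}$ is inconsistent for every sequence of realizations of $\mathrm{tp}(c/M)$ in this class.

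4) We write $a\downarrow^{\mathcal S}_M b$ if $\mathrm{tp}(a/Mb)$ implies no finite disjunction of formulas which $\mathcal S$-divide over $M$.

The invariant sequences give Conant-independence. The class of all Morley sequences gives 1-ð-independence.

**1.2 Theorem.** *There is a countable complete NSOP₄ theory $T$ such that, for every $\mathcal S$ and every model $M$:*

*(a) there are $a,b$ with $a\downarrow^{\mathcal S}_M b$ but not $b\downarrow^{\mathcal S}_M a$;*

*(b) there are $N\succ M$ and $a,b$ with $b\downarrow^{\mathcal S}_M N$ and $b\downarrow^{\mathcal S}_N a$, but not $b\downarrow^{\mathcal S}_M Na$.*

**1.2A Remark.** The number 4 is optimal. In an NSOP₃ theory Conant-independence is Kim-independence and is symmetric, by [Che], [Mu1] and [KR].

The proof is completed in 1.9. A set of vertices in a forest is *convex* if it contains every path between two of its vertices. It need not be connected.

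**1.3 Fact.** 1) *If $D$ is convex in a forest, the edges not contained in $D$ can be directed so that none leaves a vertex of $D$ and at most one leaves any other vertex.*

2) *If $D$ is a union of subtrees at pairwise distance at least 3, the same holds with "at most two".*

3) *Suppose forests $Y_i$ meet pairwise in a common subforest $D$ which is convex in each. Then their union is a forest. A set containing $D$ is convex in the union if its intersection with each $Y_i$ is convex in $Y_i$.*

*Proof.* 1) Each component of the complement of $D$ sends at most one edge to $D$. Direct it toward $D$ if there is such an edge, and otherwise toward any one of its vertices.

2) A vertex outside $D$ has at most one neighbour in $D$. Direct these edges into $D$, and direct each component of the complement toward one of its vertices.

3) A path or cycle which leaves $D$ stays in one $Y_i$ while it is outside $D$, so it cannot return to $D$. Both assertions follow. $\square_{1.3}$

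**1.4 Definition.** The vocabulary has four sorts $X,W,B,Y$, possibly empty. Its relations are $\rho\subseteq X\times W$, $E\subseteq B\times(X\cup W)$ and $\Gamma\subseteq Y^2$. Its functions are
$$\pi:Y\to W,\qquad o_0,o_1:X\times Y\to Y,\qquad s_k:Y^2\to Y\quad(k\ge1).$$
Write $u\to_x v$ if $v\ne u$ and $v\in\{o_0(x,u),o_1(x,u)\}$. The theory $T_0$ says:

(a) $(Y,\Gamma)$ is a forest and $\pi$ is constant on its components. If $u,v$ are at distance $k$, then $s_k(u,v)$ is the neighbour of $u$ on the path to $v$; otherwise $s_k(u,v)=u$.

(b) For $x\in X$ and $u,v\in Y$: ($u\to_xv$ or $v\to_xu$) if and only if ($\Gamma(u,v)$ and $\rho(x,\pi u)$).

(c) For $b\in B$, $x\in X$, $w\in W$: if $E(b,x)$ and $E(b,w)$, then $\rho(x,w)$.

Thus $\rho(x,w)$ obliges $x$ to direct every edge of the fibre $\pi^{-1}(w)$, with out-degrees at most two. In the constructions below we define $o_0,o_1$ by directing edges. Every value left unspecified is $o_j(x,u)=u$.

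A subset of a model is a substructure exactly when it is closed under $\pi,o_0,o_1$ and its $Y$-part is convex. Such a subset is again a model, so $T_0$ is a universal theory. We call a set convex when its $Y$-part is.

**1.5 Claim.** *Let $F_i$ be models of $T_0$, any two of which meet in a common substructure. Call a set flat if it lies in one $F_i$. Assume:*

*(i) any three elements which are pairwise flat form a flat set;*

*(ii) the union of the graphs $\Gamma^{F_i}$ is a forest, in which each $F_i$ is convex, and so is each $D_x=\bigcup\{F_i:x\in F_i\}$ for $x$ of sort $X$.*

*Then $\bigcup F_i$ is the universe of a model of $T_0$ having each $F_i$ as a substructure.*

*Proof.* Take the unions of $E,\Gamma,\pi$, and define $s_k$ by (a). Let $\rho$ be as given on flat pairs and true on all other pairs. Then (c) holds by (i).

Fix $x$. The values $o_j(x,u)$ for $u\in D_x$ are given, and they agree on overlaps. By (i), an edge contained in $D_x$ lies together with $x$ in some $F_i$, so it satisfies (b). In each fibre $\pi^{-1}(w)$ with $\rho(x,w)$, direct the remaining edges by 1.3(1). $\square_{1.5}$

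By 1.3(3), the hypotheses hold when there are only two $F_i$. So $T_0$ has amalgamation and joint embedding.

**1.6 Claim.** *$T_0$ has a model completion $T$, which is complete and eliminates quantifiers.*

*Proof.* It suffices to prove:

$(*)$ If $N\models T_0$, $\theta$ is quantifier free and $N\models\theta(\bar a,\bar c)$, then there is a quantifier free $\psi$, true of $\bar a$, such that every model $N'$ of $T_0\cup\{\psi(\bar a')\}$ extends to a model of $T_0\cup\{\exists\bar z\,\theta(\bar a',\bar z)\}$.

[Why? By compactness, the quantifier free types consistent with $T_0\cup\{\exists\bar z\,\theta\}$ form a closed set. By $(*)$ it is open, so it is defined by a quantifier free $\psi_\theta$. Then $T_0$ and the universal closures of the formulas $\psi_\theta\to\exists\bar z\,\theta$ axiomatize the existentially closed models. Amalgamation gives elimination of quantifiers, and joint embedding gives completeness.]

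Let $A$ be the substructure generated by $\bar a$. Choose a finite convex $F\subseteq N$, closed under $\pi$, which contains $\bar a$, $\bar c$ and the values of all subterms of $\theta(\bar a,\bar c)$. Let $K\ge3$ exceed every $k$ for which $s_k$ occurs in $\theta$.

The elements of $F_0=F\cap A$ are values of terms in $\bar a$. Let $\psi$ describe equality, the relations, and the graphs of $\pi,o_0,o_1$ on $\bar a$ and these terms. Let it also say that those lying in different components of $N$ are at distance greater than $K$.

Given $N'\models\psi(\bar a')$, identify $F_0$ with its copy in $N'$, and arrange that $F\cap N'=F_0$. On $N''=N'\cup F$ take the unions of $E,\Gamma,\pi$. Let $\rho$ be as given on pairs from $N'$ or from $F$, and true on all other pairs. Then (c) holds.

Since $A$ is convex in $N$, each component of the forest on $F\setminus F_0$ sends at most one edge to $F_0$. So the graph of $N''$ is a forest, $N'$ is convex in it, and distinct components of $F$ are at distance greater than $K$. Define $s_k$ by (a).

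For $x,u\in N'$ keep the value of $o_j(x,u)$ from $N'$. For $x,u\in F$ keep its value from $N$ whenever that value lies in $F$. These prescriptions agree, by the choice of $\psi$ and since $A$ is a substructure. It remains to direct the other edges in the fibres $\pi^{-1}(w)$ with $\rho(x,w)$.

*Case 1:* $x\in F_0$. Every edge lies in $N'$ or in $F$, so it is already directed.

*Case 2:* $x\in N'\setminus F_0$. Use 1.3(1) with $D=N'$.

*Case 3:* $x\in F\setminus F_0$. Use 1.3(2) with $D=F$.

Now $N''\models T_0$ and $N'$ is a substructure of it. All subterms of $\theta$ keep their values, and the relations on $F$ are unchanged. So $\theta$ holds in $N''$. $\square_{1.6}$

From now on we work in $T$. Any small model of $T_0$ extending a substructure of $\mathfrak C$ embeds in $\mathfrak C$ over that substructure.

**1.7 Claim.** *$T$ is NSOP₄.*

*Proof.* Suppose $\varphi$ has an infinite chain. Add Skolem functions and take an indiscernible $\varphi$-chain of length $\omega+2$. Let $M$ be the Skolem hull of its first $\omega$ terms, and call its last two terms $a_0,a_1$. Now forget the Skolem functions. We have $\varphi(a_0,a_1)$ and $a_0\equiv_Ma_1$, and $\mathrm{tp}(a_0/Ma_1)$ is finitely satisfiable in $M$.

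Let $A_j$ be generated by $Ma_j$, and let $F$ be generated by $Ma_0a_1$. Finite satisfiability gives $A_0\cap A_1=M$. Moreover:

$(*)$ Every path from a vertex $u\in A_0$ to a vertex $v\in A_1$ meets $M$.

[Why? By finite satisfiability, some vertex of $M$ is at finite distance from $v$. Suppose the path avoids $M$. Then $u,v$ lie in one component of $Y^F\setminus M$. This component sends exactly one edge to $M$, say from $u'$. By convexity $u'\in A_0\cap A_1=M$, a contradiction.]

For $i\in\mathbb Z/4$ take a copy $V_i$ of $A_0$ over $M$, with $c_i$ corresponding to $a_0$. Take a copy $F_i$ of $F$ over $M$, with $c_i,c_{i+1}$ corresponding to $a_0,a_1$. Make no other identifications, so that
$$F_{i-1}\cap F_i=V_i,\qquad F_i\cap F_{i+2}=M.$$
We check the hypotheses of 1.5.

The set of $i$ for which a given element lies in $F_i$ is a singleton, a pair of consecutive indices, or all of $\mathbb Z/4$. Three pairwise intersecting sets of this kind have a common point. This gives (i), and is where the length 4 is used.

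For (ii), let $G_i^-$ consist of $Y^M$ and the components of $Y^{F_i}\setminus M$ which meet $V_{i+1}$. Let $G_i^+$ consist of $Y^M$ and the other components. By $(*)$ we have $Y^{V_i}\subseteq G_i^+$, so $G_{i-1}^-\cap G_i^+=Y^{V_i}$. By 1.3(3), $Z_i=G_{i-1}^-\cup G_i^+$ is a forest in which $G_{i-1}^-$, $G_i^+$ and $Y^M$ are convex.

The $Z_i$ meet pairwise in $Y^M$, and each edge lies in one of them. By 1.3(3) again, their union is a forest in which any union of sets $G_i^\pm$ is convex. In particular any union of the $F_i$ is convex.

So the $F_i$ are substructures of one model of $T_0$. Embed it in $\mathfrak C$. By 1.6, $\varphi(c_i,c_{i+1})$ holds for all $i$. $\square_{1.7}$

**1.8 Claim.** *Suppose $w\in W\setminus M$ and $\neg\rho(m,w)$ for all $m\in X^M$. Then:*

1) *$\rho(z,w)$ forks over $M$;*

2) *for every $x\in X$, the formula $E(y,x)\wedge E(y,w)$ $\mathcal S$-divides over $M$.*

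*Proof.* 1) Extend the substructure $M\cup\{w\}$ by a star in the fibre of $w$, with centre $u$ and leaves $v_i$ $(i<\omega)$. No element of $X^M$ has to direct its edges, so this is a model of $T_0$. We may assume that it lies in $\mathfrak C$.

By 1.6, the sequence $\langle uv_i:i<\omega\rangle$ is $M$-indiscernible, and $uv_0\equiv_Mv_0u$. The formulas $u\to_zv_i$ are 3-inconsistent. So both $u\to_zv_0$ and $v_0\to_zu$ divide over $M$. By 1.4(b), $\rho(z,w)$ implies their disjunction.

2) Let $\langle x_iw_i:i<\omega\rangle$ be a Morley sequence in $\mathrm{tp}(xw/M)$. By part (1), $\neg\rho(x_1,w_0)$. By 1.4(c), no $y$ satisfies $E(y,x_1)\wedge E(y,w_0)$. $\square_{1.8}$

**1.9 Proof of 1.2.** To prove $a\downarrow^{\mathcal S}_Mb$ it is enough to show:

$\otimes$ For every small model $N'\supseteq Mb$, the type $\mathrm{tp}(a/Mb)$ has a complete extension $p(z,N')$ such that $\bigcup_ip(z,N_i)$ is consistent for every coheir sequence $\langle N_i:i<\omega\rangle$ in $\mathrm{tp}(N'/M)$.

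[Why? Given a disjunction implied by $\mathrm{tp}(a/Mb)$, put its parameters in $N'$. One disjunct belongs to $p$. That disjunct is consistent along a coheir sequence, so it does not $\mathcal S$-divide.]

Note that the terms of such a sequence meet pairwise in $M$.

(a) Extend $M$ by new elements $x\in X$, $w\in W$, $b\in B$, the only new relations being $E(b,x)$, $E(b,w)$ and $\rho(x,w)$. Let $a=(x,w)$. By 1.8(2), $b\downarrow^{\mathcal S}_Ma$ fails.

We verify $\otimes$. Given $N'$, add new elements $x',w'$ with $\rho(x',w')$, each having $b$ as its only $E$-neighbour. Let $\rho$ hold between a new and an old element of the appropriate sorts exactly when the old one is outside $M$. Let $x'$ direct the fibres over $W^{N'}\setminus M$, using 1.3(1). Since $b$ has no $E$-neighbour in $M$, this is a model of $T_0$. Let $p$ be the type of $x'w'$ over $N'$. It extends $\mathrm{tp}(a/Mb)$ by 1.6.

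Let $\langle N_i\rangle$ be a coheir sequence, let $b_i\in N_i$ correspond to $b$, and let $N^*$ be a model containing all the $N_i$. Add $x^*,w^*$ to $N^*$ by the same rule for $\rho$, their $E$-neighbours being exactly the $b_i$.

For $w''\in W^{N_i}\setminus M$, the fibre of $w''$ meets no $N_j$ with $j\ne i$. Let $x^*$ direct its part in $N_i$ as $p(z,N_i)$ prescribes, and extend this to the whole fibre by 1.3(1). Direct the other fibres over $W^{N^*}\setminus M$ by 1.3(1) as well. We obtain a model of $T_0$ in which each $N_i\cup\{x^*,w^*\}$ is a substructure, naturally isomorphic to $N'\cup\{x',w'\}$. So $x^*w^*$ realizes every $p(z,N_i)$.

(b) Let $N\succ M$ contain some $w_*\in W$ with $\neg\rho(m,w_*)$ for all $m\in X^M$. Extend $N$ by new elements $x,w,b$. The new relations are $E(b,x)$, $E(b,w)$, $\rho(x,w)$ and
$$\rho(x,m)\ \text{ for } m\in W^N,\qquad \rho(m,w)\ \text{ for } m\in X^N\setminus M.$$
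Let $x$ direct all fibres, and put $a=(x,w)$. By 1.8(2), $b\downarrow^{\mathcal S}_MNa$ fails.

We have $b\downarrow^{\mathcal S}_MN$ by $\otimes$, taking for $p$ the type of a new element of $B$ with no $E$-neighbours.

Finally, let $\langle x_iw_i\rangle$ be a coheir sequence in $\mathrm{tp}(a/N)$, and let $i<j$. Every $m\in W^N$ satisfies $\rho(x_i,m)$, so $\rho(x_i,w_j)$ by finite satisfiability. Every $m\in X^N$ with $\rho(m,w_*)$ lies outside $M$ and so satisfies $\rho(m,w_i)$. As $\rho(x_j,w_*)$ holds, finite satisfiability gives $\rho(x_j,w_i)$.

So 1.4(c) allows a new element whose $E$-neighbours are exactly all the $x_i$ and $w_i$. Hence $\otimes$ holds over $N$, taking for $p$ the type of a new element of $B$ whose only $E$-neighbours are $x,w$. Thus $b\downarrow^{\mathcal S}_Na$.

With 1.6 and 1.7 this proves the theorem. $\square_{1.2}$

## §2 On the complexity of having a countable universal model

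**2.1 Definition.** Let $\mathcal C$ be a finite set of finite connected graphs. A graph is *$\mathcal C$-free* if it has no subgraph, induced or not, isomorphic to a member of $\mathcal C$. A $\mathcal C$-free graph is *weakly universal* if every countable $\mathcal C$-free graph is isomorphic to a subgraph of it. It is *strongly universal* if the subgraphs can be taken induced.

For relational structures, a *weak embedding* is an injective homomorphism, and weak universality is defined accordingly.

We write $[S]$ for the set of infinite branches of a tree $S$.

**2.2 Theorem.** *From a recursive tree $S\subseteq2^{<\omega}$ one can compute a finite set $\mathcal C$ of finite connected graphs such that:*

*(a) if $[S]$ is countable, there is a countable strongly universal $\mathcal C$-free graph;*

*(b) every weakly universal $\mathcal C$-free graph has at least $|[S]|$ vertices, and if its vertex set is $\omega$, it computes every member of $[S]$.*

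**2.3 Conclusion.** 1) *The set of $\mathcal C$ admitting a countable strongly universal graph is $\Pi^1_1$-complete. So is the set of $\mathcal C$ admitting a countable weakly universal graph.*

2) *For every hyperarithmetical real $r$, some $\mathcal C$ admits a countable strongly universal graph, while every weakly universal $\mathcal C$-free graph on $\omega$ computes $r$.*

We pass from trees to machines, from machines to relational structures, and from these to graphs.

**2.4 Definition.** 1) A *track* is a set with a partial injection $s$ and a subset $Z$ disjoint from the range of $s$. The *standard* track is $\omega$, with the successor function and $Z=\{0\}$.

2) There are four *instructions*: stay, zero, up and down. They hold of a pair $(c,c')$ when, respectively,
$$c=c',\qquad c=c'\in Z,\qquad s(c)=c',\qquad s(c')=c.$$

3) A *machine* with $k$ counters is a finite set of *transitions*. Each has a source state, a target state, and an instruction for every $j<k$.

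4) A *run* on a track is an infinite sequence $\langle t_i,\bar c_i:i<\omega\rangle$ of transitions and $k$-tuples from the track. We require that the target of $t_i$ be the source of $t_{i+1}$, and that the $j$-th instruction of $t_i$ hold of $(c_{i,j},c_{i+1,j})$.

**2.5 Claim.** *From $S$ one can compute a machine such that:*

*(a) if $[S]$ is countable, there are only countably many runs on any countable track;*

*(b) for every $\eta\in[S]$ there is a run on the standard track whose sequence of transitions determines $\eta$, by a fixed algorithm.*

*Proof.* Identify $2^{<\omega}$ recursively with $\omega$. Call a state *deterministic* if it is the source of at most one transition, or of exactly two which give some counter the instructions zero and down respectively.

Counter machines compute all recursive functions [Mi]. So for $e=0,1$ there is a deterministic program $P_e$ with the following behaviour on the standard track. Started at $(\sigma,0,\dots,0)$, it finishes at $(\sigma^\frown e,0,\dots,0)$ if $\sigma^\frown e\in S$, and otherwise it gets stuck. We may assume $k\ge2$.

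Our machine has one nondeterministic state $q$, with two transitions which move no counter and start $P_0$ and $P_1$. Each $P_e$ is followed by a deterministic routine. It decreases every counter $j\ge1$ until that counter is in $Z$, transfers counter 0 to counter 1 one unit at a time, transfers it back, and returns to $q$.

For (b), start at $q$ with the empty string and choose according to $\eta$.

For (a), note that on any track zero and down exclude each other, and a transition determines the next tuple. So a run is determined by its first term and its sequence of choices at $q$.

On the first return to $q$ the routine has been completed. Hence each counter is then at a point $s^n(z)$ with $z\in Z$, and $n=0$ for all counters but counter 0. Such a point determines $n$. From then on, replacing $s^n(z)$ by $n$ gives a run on the standard track. So an infinite sequence of choices is, after its first term, a final segment of a member of $[S]$. There are countably many such sequences, and countably many finite ones. $\square_{2.5}$

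**2.6 Definition.** We consider relational structures whose relations hold only of tuples with distinct entries. A class of them, in a finite vocabulary, is *finitely constrained* if it is defined by forbidding weak embeddings of finitely many finite connected structures, each having a nonempty relation.

Given the machine of 2.5, take unary symbols $Z$ and $Q_t$ (for transitions $t$), and binary symbols $s$, $R$, $I_j$, $O_j$ (for $j<k$). Call the $I_j,O_j$ *pointers* and the $Q_t$ *labels*.

An element is a *position* if it lies in $Z$, in the field of $s$, or in the range of a pointer. It is a *step* if it has a label, or lies in the field of $R$ or the domain of a pointer. A step $x$ is *active* if it has a label $Q_t$ and, for every $j$, there are $c,c'$ with $I_j(x,c)$ and $O_j(x,c')$ which satisfy the $j$-th instruction of $t$.

Let $\mathcal K$ be the class of structures in which:

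(a) no position is a step, the labels are disjoint, and $Z$ is disjoint from the range of $s$;

(b) $s$, $s^{-1}$ and the pointers are partial functions;

(c) if $R(x,y)$, $Q_t(x)$ and $Q_{t'}(y)$, then the target of $t$ is the source of $t'$; and if $R(x,y)$, $O_j(x,c)$ and $I_j(y,c')$, then $c=c'$;

(d) an active step has at most one $R$-successor.

A failure of any clause has a connected witness of bounded size, and is preserved by weak embeddings. So $\mathcal K$ is finitely constrained, effectively in $S$.

**2.7 Claim.** 1) *If $[S]$ is countable, $\mathcal K$ has a countable weakly universal member.*

2) *If $U\in\mathcal K$ is weakly universal, then $|U|\ge|[S]|$. Any oracle which enumerates the relations of $U$ computes every member of $[S]$.*

*Proof.* 1) Call a member of $\mathcal K$ *reduced* if only active steps have $R$-successors. We regard reduced structures as two-sorted, with a sort of positions and a sort of steps; unused elements may be put in either sort. In a reduced structure $s$, $s^{-1}$, $R$ and the pointers are partial functions. A substructure is *closed* if it is closed under them.

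Closed substructures are reduced. The union of two reduced structures over a common closed substructure is reduced, since each clause of 2.6 concerns only the closure of one element.

There are only countably many finitely generated reduced structures, up to isomorphism. Indeed, the steps of such a structure form finitely many forward $R$-orbits. All terms of an orbit are active, except possibly a last one. By 2.6(c), the $j$-th pointers of its active terms lie in one component of $s$. So the track of positions has finitely many components. Each is a cycle or a finite or infinite path, with at most its first point in $Z$. Thus there are countably many possible tracks.

Fix the track. List the orbits one after another, stopping each just before it reaches a step already listed. The structure is determined by the labels and pointers along these finitely many lists, together with the $R$-successor, if any, of the last term of each finite list. An infinite list describes a run. So by 2.5(a) there are countably many possibilities.

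The usual Fraïssé construction now gives a countable reduced $U$ in which every countable reduced structure embeds as a closed substructure. Obtain $U^+$ by adding to $R$ all pairs $(x,y)$ of distinct steps which obey 2.6(c) and in which $x$ is inactive. Activity does not depend on $R$, so $U^+\in\mathcal K$.

Given a countable $A\in\mathcal K$, delete the $R$-pairs which begin at inactive steps, and embed the result in $U$ as a closed substructure. The image of a step has exactly the same labels and pointers as the step. So the deleted pairs are mapped into $R^{U^+}$, and we have a weak embedding of $A$ into $U^+$.

2) For $\eta\in[S]$, let $\langle t_i,\bar c_i\rangle$ be the run from 2.5(b). Let $A_\eta\in\mathcal K$ consist of the standard track and steps $x_i$ with
$$Q_{t_i}(x_i),\qquad I_j(x_i,c_{i,j}),\qquad O_j(x_i,c_{i+1,j}),\qquad R(x_i,x_{i+1}).$$
Embed $A_\eta$ weakly in $U$. The images of the $x_i$ are active. So by 2.6(a),(d), the image of $x_0$ determines the later images and their labels, and hence $\eta$. They can be found by searching an enumeration of the relations of $U$. $\square_{2.7}$

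**2.8 Claim.** *From any finitely constrained class $\mathcal K$ one can compute a finite set $\mathcal C$ of finite connected graphs such that:*

*(a) if $\mathcal K$ has a countable weakly universal member, there is a countable strongly universal $\mathcal C$-free graph;*

*(b) in every weakly universal $\mathcal C$-free graph, a weakly universal member of $\mathcal K$ is existentially definable.*

*Proof.* We use a standard graph from the theory of homomorphisms (see [HN]). For a large $h$, let $H$ have vertices $0,\dots,3h$. Its edges are $\{0,3h\}$ and the pairs at difference 1 or 2. It is connected, and each vertex lies in a triangle.

$H$ is not 3-colourable, since a 3-colouring would have period 3. But $H-v$ is 3-colourable for every $v$: colour $i<v$ by $i$ and $i>v$ by $i+2$, modulo 3. So every endomorphism of $H$ is an automorphism.

The only edge in no triangle is $\{0,3h\}$. An automorphism fixing 0 fixes 1 and 2, which have degrees 3 and 4, and then each further vertex in turn. So the only automorphisms are the identity and the reflection $i\mapsto3h-i$.

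For each relation symbol $P$, of arity $r$, choose *ports* $p_{P,1},\dots,p_{P,r}$ in the interval $(0,3h/2)$. All the ports are to be distinct.

A vertex of a graph $G$ is a *node* if it is adjacent to, but outside, the range of some homomorphism $H\to G$. Let $A(G)$ be the structure on the nodes in which $P(x_1,\dots,x_r)$ holds when the $x_i$ are distinct and there is an injective homomorphism $g:H\to G$ such that each $x_i$ is outside its range and adjacent to $g(p_{P,i})$. An embedding of $G$ as a subgraph of $G'$ induces a weak embedding $A(G)\to A(G')$.

Call $G$ *legal* if:

(α) every homomorphism $H\to G$ is an isomorphism onto an induced subgraph, each vertex of which has at most one neighbour outside it;

(β) no node lies in a triangle;

(γ) no two nodes are adjacent or have a common neighbour;

(δ) $A(G)\in\mathcal K$.

A failure of one of these clauses persists in supergraphs, and is witnessed by a connected subgraph of size below a computable bound. Let $\mathcal C$ consist of the illegal connected graphs below this bound. Then the legal graphs are exactly the $\mathcal C$-free ones.

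By [CSS, Theorem 4], a finite set of finite connected graphs closed under homomorphic images admits a countable strongly universal graph. So there is a countable graph $\Omega$ which receives no homomorphism from $H$, and which contains every countable graph with this property as an induced subgraph.

Let $A\in\mathcal K$ be countable. An *attachment* is a partial map $a$ from the vertices of $H$ to $A$ satisfying two conditions. First, adjacent vertices do not receive the same value. Second, for $a'$ equal to $a$ or to $a$ composed with the reflection, if the values $a'(p_{P,1}),\dots,a'(p_{P,r})$ are defined and distinct, then they satisfy $P$.

The graph $G_A$ has three parts:

(i) the set $A$, with no edges inside it;

(ii) for each attachment $a$, countably infinitely many copies of $H$, with vertex $i$ joined to $a(i)$ when this is defined;

(iii) the set $\Omega\times(A\cup\{*\})$, where $(v,c)$ is joined to $c$ if $c\in A$, and is joined to $(v',c')$ if $v,v'$ are adjacent, unless $c=c'\in A$.

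No point of $A$ lies in a triangle. So a homomorphism from $H$ maps into one of the copies or into part (iii). The latter is impossible, since part (iii) projects to $\Omega$. Thus the homomorphism is the identity or the reflection onto a copy.

Every point of $A$ is a node, by the attachments defined only at 0. Every tuple in $P^A$ is represented by an attachment defined only at the ports of $P$. Hence $A(G_A)=A$ and $G_A$ is legal.

This proves (b): if $G_A$ is a subgraph of a legal graph $G$, then $A$ weakly embeds in $A(G)\in\mathcal K$.

For (a), let $U\in\mathcal K$ be countable and weakly universal, and let $G$ be a countable legal graph. Call the copies of $H$ in $G$ *blocks*. By (β), no vertex of a block is a node. So distinct blocks are disjoint and have no edges between them.

Call a vertex *free* if it is neither a node nor in a block. A free vertex $v$ has no neighbour in a block. By (γ) it is adjacent to at most one node $\nu(v)$; put $\nu(v)=*$ if there is none. By (β), adjacent free vertices do not share a node. The graph on the free vertices receives no homomorphism from $H$, so it has an induced embedding $f$ into $\Omega$.

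Take a weak embedding $e:A(G)\to U$, and put $e(*)=*$. Map the nodes by $e$, and each free vertex $v$ to $(f(v),e(\nu(v)))$. Each block, identified with $H$, defines an attachment $a$ for $A(G)$, by (α) and (β). Then $e\circ a$ is an attachment for $U$. Map the block to a copy of $H$ with this attachment, using different copies for different blocks. This is an induced embedding of $G$ into $G_U$. $\square_{2.8}$

**2.9 Proof of 2.2.** Apply 2.8 to the class of 2.6, and use 2.7. $\square_{2.2}$

**2.10 Proof of 2.3.** 1) Given a recursive tree $Q\subseteq\omega^{<\omega}$, let $S$ consist of the initial segments of the strings
$$0^{n_0}1\varepsilon_0\,0^{n_1}1\varepsilon_1\cdots0^{n_{l-1}}1\varepsilon_{l-1}\,0^m,\qquad\langle n_0,\dots,n_{l-1}\rangle\in Q,\ \varepsilon_i\in\{0,1\},\ m<\omega.$$
Then $S$ is recursive, and $[S]$ is countable exactly when $Q$ is well founded. So by 2.2 both sets are $\Pi^1_1$-hard.

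The upper bound is a standard argument; compare [CSS, Theorem 2]. In the strong case let $\Delta$ be the set of existential formulas. In the weak case keep only those in which the edge relation occurs positively. Let a *type* be a maximal set of $\Delta$-formulas, in finitely many variables, consistent with being a $\mathcal C$-free graph. We claim that a countable universal graph exists if and only if there are countably many types.

A universal graph realizes every type, which gives one direction. For the other, we use two consequences of compactness. First, by a chain argument, every countable $\mathcal C$-free graph embeds in a countable one in which each tuple realizes a type. Second, if $\bar a$ in $G$ realizes a type $p(\bar x)$ and $q(\bar x,y)\supseteq p$ is a type, then $G$ embeds in a $\mathcal C$-free graph realizing $q(\bar a,y)$.

If there are countably many types, a chain of such extensions gives a countable graph which realizes all types, and in which all these requirements are met. Any countable $\mathcal C$-free graph in which each tuple realizes a type embeds in it, one vertex at a time. This proves the claim.

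The set of types is arithmetical, uniformly in $\mathcal C$. An arithmetical set of reals is countable if and only if all its members are hyperarithmetical [Sa]. This is a $\Pi^1_1$ condition.

2) There is a recursive tree $Q\subseteq\omega^{<\omega}$ with exactly one branch, and this branch computes $r$ [Sa]. Define $S$ as above, omitting the $\varepsilon_i$. Then $[S]$ is countable, and one of its members computes $r$. Apply 2.2. $\square_{2.3}$

## References

[Ch] G. Cherlin, Forbidden substructures and combinatorial dichotomies: WQO and universality, *Discrete Math.* 311 (2011).

[CS] G. Cherlin and S. Shelah, Universal graphs with a forbidden subgraph: block path solidity, arXiv:1404.5757.

[CSS] G. Cherlin, S. Shelah and N. Shi, Universal graphs with forbidden subgraphs and algebraic closure, *Adv. in Appl. Math.* 22 (1999).

[CShi] G. Cherlin and N. Shi, Forbidden subgraphs and forbidden substructures, *J. Symbolic Logic* 66 (2001), 1342–1352.

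[Che] A. Chernikov, SOP₂ = SOP₃, arXiv:2608.13291.

[Co] G. Conant, An axiomatic approach to free amalgamation, *J. Symbolic Logic* 82 (2017).

[EHN] D. Evans, J. Hubička and J. Nešetřil, Automorphism groups and Ramsey properties of sparse graphs, *Proc. London Math. Soc.* 119 (2019).

[HN] P. Hell and J. Nešetřil, *Graphs and Homomorphisms*, Oxford, 2004.

[KR] I. Kaplan and N. Ramsey, On Kim-independence, *J. Eur. Math. Soc.* 22 (2020).

[KRS] I. Kaplan, N. Ramsey and S. Shelah, Local character of Kim-independence, *Proc. Amer. Math. Soc.* 147 (2019).

[Ki] B. Kim, Simplicity, and stability in there, *J. Symbolic Logic* 66 (2001).

[Mi] M. Minsky, *Computation: Finite and Infinite Machines*, Prentice-Hall, 1967.

[Mu1] S. Mutchnik, On NSOP₂ theories, arXiv, 2022.

[Mu2] S. Mutchnik, Conant-independence and generalized free amalgamation, arXiv, 2022.

[Mu3] S. Mutchnik, On the properties SOP$_{2^{n+1}+1}$, arXiv, 2023.

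[Mu4] S. Mutchnik, An NSOP₁ theory without the existence axiom, arXiv, 2024.

[Sa] G. Sacks, *Higher Recursion Theory*, Springer, 1990.

[ST] V. Salo and I. Törmä, Constructions with countable subshifts of finite type, arXiv:1310.0654.

[Sh500] S. Shelah, Toward classifying unstable theories, *Ann. Pure Appl. Logic* 80 (1996), 229–255.
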